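\documentclass{article}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}

\title{Abundance of convex billiards\\
 with infinitely many rational caustics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\cC{{\mathcal C}}
\def\cK{{\mathcal K}}
\def\del{\partial}

\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}
\maketitle

\begin{abstract}
We prove that billiard tables with infinitely many rational caustics
 are dense among real-analytic convex tables of positive curvature.
The caustics are convex, have rotation numbers of the form $1/q$,
 and accumulate on the boundary.
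We also prove the same density among tables of constant width.
In particular, ellipses are not the only tables with two rational caustics,
 which answers a question of Tabachnikov.
\end{abstract}

\section{Introduction}
\label{sec:introduction}
This article brings a perturbation scheme from KAM theory
 to a problem on the caustics of convex billiards.
By a {\it table} we mean a bounded convex plane domain
 whose boundary is real-analytic and has positive curvature.
A closed convex curve inside a table is a {\it caustic}
 if a trajectory tangent to it stays tangent to it after each reflection.
The caustic is {\it rational} if all these trajectories are periodic.
For $q \geq 3$, we call it a {\it $q$-caustic}
 if it is real-analytic, has positive curvature,
 and all these trajectories are convex $q$-gons.
Its rotation number is then $1/q$.

By Poncelet's theorem, an ellipse has a $q$-caustic for every $q \geq 3$.
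The Birkhoff--Poritsky conjecture asserts that
 ellipses are the only integrable tables,
 and rational caustics are central to the work on it.
Avila, De Simoi, and Kaloshin \cite{ADK} proved that
 a table close to an ellipse of small eccentricity is an ellipse
 if it has a $q$-caustic for every $q \geq 3$.
Kaloshin and Sorrentino \cite{KS} removed the condition on the eccentricity.
Koval \cite{Ko} showed that, near almost every ellipse,
 it is enough to have all the rational caustics of small rotation number.
See Bialy and Mironov \cite{BM22}
 for a global result on centrally symmetric tables.

A single rational caustic gives no rigidity.
Innami \cite{In} constructed non-elliptic tables
 with a circle of $3$-periodic orbits,
 and Baryshnikov and Zharnitsky \cite{BZ} treated arbitrary periods.
Kaloshin and Zhang \cite{KZ} proved that
 tables with one rational caustic are dense,
 in the smooth and in the real-analytic category.

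Tabachnikov asked whether a table other than an ellipse can have
 rational caustics with {\it two} different rotation numbers
 (see \cite{BFG}).
The difficulty is already visible at the disk.
There a $q$-caustic imposes, to first order,
 one condition on each Fourier mode of the boundary divisible by $q$,
 so two caustics compete for infinitely many modes.
Zhang \cite{Zh} and Kaloshin and Koudjinan \cite{KK}
 gave rigidity statements for deformations of the disk
 which keep a circle of $2$-periodic orbits and one more rational caustic.
We know of no earlier example of a non-elliptic table
 with two rational caustics, even with a boundary that is only smooth.
Our first result gives infinitely many of them, for a dense set of tables.

We identify a table with its support function $h$ on $\TT=\RR/2\pi\ZZ$.
Thus a table is a real-analytic function $h$
 whose radius of curvature $R=h+h''$ is positive.
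Put $A(r)=\{x \in \CC/2\pi\ZZ \mid |\Img x| \leq r\}$
 and let $\|\cdot\|_r$ be the supremum norm on $A(r)$.
\begin{thm}
\label{thm:main}
For any table $h$, there exists $\rho>0$ with the following property.
For any infinite set $Q$ of positive integers and any $\epsilon>0$,
 there exists a table $h_\infty$ such that
\begin{enumerate}
\item $h_\infty$ extends holomorphically to a neighborhood of $A(\rho)$
 and $\|h_\infty-h\|_\rho<\epsilon$,
\item $h_\infty$ has a $q$-caustic for infinitely many $q \in Q$,
 and these caustics converge to the boundary.
\end{enumerate}
\end{thm}
If $h$ is not an ellipse and $\epsilon$ is small,
 then $h_\infty$ is not an ellipse.
So the answer to Tabachnikov's question is yes.
Moreover, the hypothesis `for every $q \geq 3$' in \cite{ADK,KS}
 cannot be weakened to `for infinitely many $q$',
 even for real-analytic tables.
The tables in the theorem are also $C^\infty$-dense
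 among smooth convex domains of positive curvature.
The periods that we obtain grow very fast,
 so the theorem does not conflict with the Birkhoff--Poritsky conjecture.

A table has {\it constant width} if $h(\theta)+h(\theta+\pi)$ is constant.
Its double normals then form a circle of $2$-periodic orbits.
Our second result says that this circle can be kept as well.
\begin{thm}
\label{thm:width}
If the table $h$ in Theorem \ref{thm:main} has constant width,
 then $h_\infty$ can be chosen to have constant width.
\end{thm}
This applies to the disk.
The periods depend on $\epsilon$,
 so we do not obtain a deformation with fixed periods
 of the kind studied in \cite{Zh,KK}.

The proof follows the scheme by which Asaoka \cite{As} obtained
 real-analytic area-preserving maps with many periodic points.
One keeps in reserve an invariant circle which survives perturbation,
 together with a complex neighborhood of it.
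One uses it to make a circle of periodic points by a small analytic perturbation,
 gives up a little of the neighborhood, and repeats.
The reserve in \cite{As} is a KAM circle.
Ours is the boundary of the table,
 which is the limit of Lazutkin's KAM caustics \cite{La}.
In \cite{As}, each circle of periodic points is broken at once
 into non-degenerate orbits, which later perturbations cannot destroy.
We have to keep the circles themselves.
Each of them has infinite codimension,
 and only one function of one variable is at our disposal.

The new point is the way the circles are made independent.
Each $q$-caustic comes with a complex annulus,
 and its linearized equation involves the perturbation
 only through an average over a rotation of order $q$ of this annulus.
Hence the singularities of the perturbation can be gathered
 on short arcs of the boundary of the annulus.
If these arcs stick out of the annuli of the other caustics,
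 the caustics interact only through a compact operator.

We use the generating function of Bialy and Mironov \cite{BM17},
 expansions near the boundary as in \cite{La,MM},
 and the Lagrangian form of the Newton method due to Levi and Moser \cite{LM}.
The average mentioned above is
 the subharmonic Melnikov potential (see \cite{RR}),
 and separating singularities by Cauchy integrals is classical (see \cite{Ar}).
We prove everything that we need from these sources.

\section{Circles of periodic points}
\label{sec:circles}
We call a function {\it holomorphic on a set}
 if it is holomorphic on a neighborhood of that set,
 and {\it real} if it commutes with complex conjugation.
A map $U$ has {\it degree one} if $U(x+2\pi)=U(x)+2\pi$.
We also regard such a map as a map into $\CC/2\pi\ZZ$.

\subsection{The invariance equation}
\label{subsec:equation}
Put $\mathbf{n}(\phi)=(\cos\phi,\sin\phi)$.
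Let $(\phi,p)$ denote the line
 $\{z \mid \langle z,\mathbf{n}(\phi)\rangle=p\}$,
 oriented by $\mathbf{n}'(\phi)$.
The boundary point of a table $h$ with outer normal $\mathbf{n}(\theta)$
 is $h(\theta)\mathbf{n}(\theta)+h'(\theta)\mathbf{n}'(\theta)$.
Hence the reflection at this point with angle $\delta \in (0,\pi)$ is
\begin{equation*}
 (\theta-\delta,\;h(\theta)\cos\delta-h'(\theta)\sin\delta)
 \longmapsto
 (\theta+\delta,\;h(\theta)\cos\delta+h'(\theta)\sin\delta).
\end{equation*}
In other words, the billiard map sends $(\phi_1,-S_1)$ to $(\phi_2,S_2)$,
 where
\begin{equation*}
 S(\phi_1,\phi_2)=2h\left(\frac{\phi_1+\phi_2}{2}\right)
 \sin\left(\frac{\phi_2-\phi_1}{2}\right)
\end{equation*}
 and the subscripts of $S$ denote partial derivatives.
We have $S_{12}=\frac{1}{2}R(\theta)\sin\delta$.

Fix $\omega>0$ and write $u^\pm(x)=u(x\pm\omega/2)$ and $\nabla u=u^+-u^-$.
To a map $U$ of degree one, we associate the functions
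\begin{equation*}
 \theta=\frac{U^++U^-}{2},\quad
 \delta=\frac{\nabla U}{2},\quad
 w=\frac{\sin\delta}{\omega},\quad
 a=\frac{1}{2}R(\theta)\sin\delta\cdot (U')^+(U')^-,
\end{equation*}
 and
\begin{equation*}
 E(h,U)(x)=S_2(U(x-\omega),U(x))+S_1(U(x),U(x+\omega)).
\end{equation*}
The function $E(h,U)$ is linear in $h$.
It is holomorphic on $A(r)$
 if $U$ is holomorphic on $A(r)$ and $h$ is holomorphic on $\theta(A(r))$.

Let $\omega=2\pi/q$.
We say that a real-analytic map $U$ of degree one
 {\it represents a $q$-caustic} of $h$
 if $E(h,U)=0$ and, on the real line,
\begin{equation}
\label{eqn:convex}
 U'>0,\qquad \delta<\pi/2,\qquad g+g''>0,
\end{equation}
 where $g$ is defined by $g(U(x))=S_2(U(x-\omega),U(x))$.
In this case the lines $(U(x),g(U(x)))$ are the tangent lines
 of the curve with support function $g$,
 and the billiard map acts on them by $x \mapsto x+\omega$.
So this curve is a $q$-caustic.

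For $\omega=2\pi/q$ and a $2\pi$-periodic function $u$, put
\begin{equation*}
 Pu(x)=\frac{1}{q}\sum_{l=0}^{q-1}u(x+l\omega),\qquad
 \Pi u=Pu-\frac{1}{2\pi}\int_0^{2\pi}u(x)\,dx.
\end{equation*}
A holomorphic function on $A(r)$
 has the same mean on all horizontal circles.
Comparing this mean with a Riemann sum, we get
\begin{equation}
\label{eqn:Riemann}
 \|\Pi u\|_r \leq \omega\|u'\|_r.
\end{equation}

\begin{lemma}
\label{lemma:identities}
Put $E=E(h,U)$.
The function $U'E$ has zero mean, and
\begin{equation}
\label{eqn:LM}
 U'\cdot D_UE(h,U)[U'v]=U'E'v+\nabla(a\nabla v)
\end{equation}
 for any periodic function $v$.
If $\omega=2\pi/q$, then
\begin{equation}
\label{eqn:action}
 P(U'E)(x)=2\omega\,\bigl(\Pi(w\cdot h\circ\theta)\bigr)'(x+\omega/2).
\end{equation}
\end{lemma}
\begin{proof}
Put $\zeta=S(U^-,U^+)=2\omega\, w\cdot h\circ\theta$
 and $B(x)=S_2(U(x-\omega),U(x))U'(x)$.
By the chain rule,
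\begin{equation*}
 U'(x)E(x)=\zeta'(x+\omega/2)+B(x)-B(x+\omega).
\end{equation*}
This gives the first assertion and (\ref{eqn:action}).
Since $E'=D_UE[U']$, the value of $D_UE[U'v]-E'v$ at $x$ is
\begin{multline*}
 S_{12}(U(x),U(x+\omega))\,U'(x+\omega)\,(v(x+\omega)-v(x))\\
 -S_{12}(U(x-\omega),U(x))\,U'(x-\omega)\,(v(x)-v(x-\omega)).
\end{multline*}
Multiplying by $U'(x)$, we obtain (\ref{eqn:LM}).
\end{proof}

\begin{lemma}
\label{lemma:difference}
Let $\omega=2\pi/q$, and let $a$ and $F$ be real holomorphic functions on $A(r)$
 with $\Rea a \geq \omega/M$, $|a| \leq M\omega$, and $PF=0$.
Then $\nabla(a\nabla v)=F$ has a real holomorphic solution on $A(r)$
 with $\|v\|_r \leq Cq^3\|F\|_r$, where $C$ depends only on $M$.
\end{lemma}
\begin{proof}
Put $Iu(x)=q^{-1}\sum_{l=0}^{q-1}l\,u(x+\omega/2+l\omega)$.
Then $\|Iu\|_r \leq q\|u\|_r$ and $\nabla Iu=u-Pu$.
Since $\Rea(1/a) \geq M^{-3}\omega^{-1}$,
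 the $\omega$-periodic function $f=-P(IF/a)/P(1/a)$ is holomorphic on $A(r)$
 and $\|f\|_r \leq M^4\|IF\|_r$.
We have $P((IF+f)/a)=0$.
Hence $v=I((IF+f)/a)$ is the required solution.
\end{proof}

\subsection{Approximate circles near the boundary}
\label{subsec:boundary}
The {\it Lazutkin map} of a table $h$ is
 the map $L$ of degree one such that $L(0)=0$
 and $R(L)(L')^3$ is a positive constant $\ell$.
Its inverse is $z \mapsto \ell^{-1/3}\int_0^z R^{1/3}$.
\begin{lemma}
\label{lemma:formal}
Suppose that $L$ is holomorphic on $A(r)$
 and $h$ is holomorphic on $L(A(r))$.
There exist real holomorphic functions $v_1,v_2,\dots$ on $A(r)$
 with zero mean such that, for each $m$, the map
\begin{equation*}
 U_{m,\omega}=L+L'\cdot(\omega^2v_1+\dots+\omega^{2m}v_m)
\end{equation*}
 satisfies $\|U_{m,\omega}'\cdot E(h,U_{m,\omega})\|_r=O(\omega^{2m+5})$
 as $\omega \to 0$.
\end{lemma}
\begin{proof}
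For fixed $U$, the function $E(h,U)$ is holomorphic and odd in $\omega$.
With $\theta=(\phi_1+\phi_2)/2$ and $\delta=(\phi_2-\phi_1)/2$, we have
\begin{equation*}
 S(\phi_1,\phi_2)=\int_{\phi_1}^{\phi_2}h
 -\frac{1}{3}R(\theta)\delta^3+O(\delta^5),
\end{equation*}
 and the integral does not contribute to $E$.
It follows that
\begin{equation*}
 E(h,U)=\omega^3\left(\frac{1}{8}\bigl(R(U)(U')^2\bigr)'
 -\frac{1}{24}R'(U)(U')^3\right)+O(\omega^5).
\end{equation*}
Thus $U'E(h,U)=\omega^3G(U,\omega)$, where $G$ is even in $\omega$ and
\begin{equation*}
 G(U,0)=\frac{1}{12}\bigl(R(U)(U')^3\bigr)'.
\end{equation*}
We have $G(L,0)=0$,
 and the derivative of $G(\cdot,0)$ at $L$ in the direction $L'v$
 is $\ell v''/4$.

Put $U_{0,\omega}=L$, and suppose that
 $G(U_{m-1,\omega},\omega)=\omega^{2m}G_m+O(\omega^{2m+2})$.
The function $G_m$ is real holomorphic on $A(r)$,
 and it has zero mean by Lemma \ref{lemma:identities}.
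Let $v_m$ be the periodic solution of $\ell v_m''/4=-G_m$ with zero mean.
Then $G(U_{m,\omega},\omega)=O(\omega^{2m+2})$.
\end{proof}

Put $\alpha=v_1+L''/(8L')$.
For $m \geq 1$, the map $\theta$ associated with $U_{m,\omega}$ satisfies
\begin{equation}
\label{eqn:alpha}
 \theta(x)=L\bigl(x+\omega^2\alpha(x)\bigr)+O(\omega^4).
\end{equation}
We say that the table $h$ is {\it non-degenerate} if $\alpha$ is not constant.
This property persists under perturbations of $h$
 which are small on a fixed complex neighborhood of $\TT$.
A disk is degenerate.
\begin{lemma}
\label{lemma:non-degenerate}
For small $s>0$, the table $h_\star(\theta)=1+s\cos 3\theta$ is non-degenerate.
For any table $h$, the table $(1-t)h+th_\star$ is non-degenerate
 for all but finitely many $t \in [0,1]$.
\end{lemma}
\begin{proof}
The formal series $U=L+L'\sum_m\omega^{2m}v_m$ solves $E(h_\star,U)=0$,
 and it is the identity for $s=0$.
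Let $u$ be its derivative in $s$ at $s=0$, and put $\delta=\omega/2$.
By (\ref{eqn:LM}),
\begin{equation*}
 2(\cos\delta\sin3\delta-3\sin\delta\cos3\delta)\sin3x
 +\frac{1}{2}\sin\delta\cdot\nabla^2u=0.
\end{equation*}
This determines the series $u$ up to constants, and gives
\begin{equation*}
 \frac{u^++u^-}{2}=\cot3\delta\,(\cot\delta-3\cot3\delta)\sin3x
 =\left(\frac{8}{9}-\frac{14}{27}\omega^2+\cdots\right)\sin3x
\end{equation*}
 up to constants.
By (\ref{eqn:alpha}), $\alpha'(x)=-\frac{14}{9}s\cos3x+O(s^2)$.
This proves the first assertion.
The function $\alpha'(x)$ of the table $(1-t)h+th_\star$
 is real-analytic in $(t,x)$
 and does not vanish identically for $t=1$.
This proves the second.
\end{proof}

\section{General case}
\label{sec:general}

\subsection{The linear problem}
\label{subsec:linear}
A {\it collar} is a quadruplet $\cC=(q,U,r,\xi)$,
 where $q \geq 3$, $r>0$, $\xi \in \RR$,
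 and $U$ is a real holomorphic map of degree one on $A(r)$
 with $\Rea U'>0$ and $w \neq 0$ on $A(r)$.
Here and below, $\theta$, $w$, $a$, $E$, $P$, and $\Pi$
 are taken with $\omega=2\pi/q$,
 and they carry the same index as the collar.
Since $\Rea\theta' \geq \min\Rea U'$, integration along segments gives
\begin{equation}
\label{eqn:Lipschitz}
 \dist(\theta(t),\theta(x)) \geq (\min\Rea U')\cdot\dist(t,x)
 \qquad (t,x \in A(r)).
\end{equation}
So $\theta$ embeds $A(r)$ in $\CC/2\pi\ZZ$.
Let $J$ be the union of the two segments $[\xi,\xi+\omega]\pm ir$,
 oriented as parts of $\del A(r)$.
Put
\begin{equation*}
 D=\theta(A(r)),\qquad \Gamma=\theta(J) \subset \del D.
\end{equation*}

We say that collars $\cC_1,\dots,\cC_n$ are {\it separated}
 if $\Gamma_j \cap D_k=\emptyset$ for $j \neq k$.
Let
\begin{equation*}
 \kappa(z)=\frac{1}{4\pi i}\cot\frac{z}{2}
\end{equation*}
 be the Cauchy kernel of the cylinder.
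For separated collars, $t \in J_k$, and $x \in A(r_j)$, put
\begin{equation}
\label{eqn:kernel}
 K_{jk}(t,x)=\frac{w_j(x)\theta_k'(t)}{w_k(t)}\,
 \kappa(\theta_k(t)-\theta_j(x))-
\begin{cases}
 \kappa(t-x) & (j=k),\\ 0 & (j \neq k).
\end{cases}
\end{equation}
These kernels have no poles.
For $j \neq k$ this is the separation,
 and for $j=k$ the simple poles of the two terms at $x=t$ cancel.
For $m=(m_k) \in \bigoplus_kC^0(J_k)$, define
\begin{equation}
\label{eqn:operator}
 (\cK m)_j(x)=\sum_{k=1}^nq_k\int_{J_k}
 m_k(t)\,\bigl(\Pi_jK_{jk}(t,\cdot)\bigr)(x)\,dt.
\end{equation}
The function $(\cK m)_j$ is holomorphic on $A(r_j)$ and is fixed by $\Pi_j$.
Restricting it to $J_j$,
 we regard $\cK$ as an operator on $\bigoplus_kC^0(J_k)$.
We identify each segment affinely with $[0,1]$,
 so that this space depends only on $n$.
Since $J_k$ has length $4\pi/q_k$, the blocks of $\cK$ satisfy
\begin{equation}
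\label{eqn:blocks}
 \|\cK_{jk}\| \leq 4\pi\sup_{t \in J_k}\|\Pi_jK_{jk}(t,\cdot)\|_{r_j}.
\end{equation}

\begin{lemma}
\label{lemma:linear}
Let $\cC_1,\dots,\cC_n$ be separated collars such that $1+\cK$ is invertible.
For each $j$, let $e_j$ be a real holomorphic function on $A(r_j)$
 with $\Pi_je_j=e_j$.
Then there exists a real holomorphic function $\eta$
 on the complement of $\bigcup_k\Gamma_k$ in $\CC/2\pi\ZZ$ such that
\begin{equation*}
 \Pi_j(w_j\cdot\eta\circ\theta_j)=e_j \quad\text{on } \Int A(r_j)
\end{equation*}
 for all $j$.
If $\dist(z,\bigcup_k\Gamma_k) \geq d$ and $0<d \leq 1$, then
\begin{equation*}
 |\eta^{(l)}(z)| \leq Cd^{-1-l}\max_j\|e_j\|_{r_j}
 \qquad (0 \leq l \leq 3),
\end{equation*}
 where $C$ depends only on $n$
 and on upper bounds for $\|(1+\cK)^{-1}\|$ and $\|\theta_k'/w_k\|_{r_k}$.
\end{lemma}
\begin{proof}
Let $m$ be the solution of $m+\cK m=(e_j|_{J_j})_j$.
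The formula $m_j=e_j-(\cK m)_j$ extends $m_j$
 to a holomorphic function on $A(r_j)$ with $\Pi_jm_j=m_j$.
Put
\begin{equation}
\label{eqn:eta}
 \eta(z)=\sum_{k=1}^nq_k\int_{J_k}
 m_k(t)\,\frac{\theta_k'(t)}{w_k(t)}\,\kappa(\theta_k(t)-z)\,dt.
\end{equation}
The estimates follow by differentiating under the integral.
The function $m_j$ is $\omega_j$-periodic,
 and the translates of $J_j$ by multiples of $\omega_j$ tile $\del A(r_j)$.
Hence Cauchy's formula gives
\begin{equation*}
 P_j\left(q_j\int_{J_j}m_j(t)\kappa(t-\cdot)\,dt\right)
 =\int_{\del A(r_j)}m_j(t)\kappa(t-\cdot)\,dt=m_j
\end{equation*}
 on $\Int A(r_j)$.
Since $m_j$ has zero mean, the same holds with $\Pi_j$ in place of $P_j$.
By (\ref{eqn:kernel}) and (\ref{eqn:operator}),
 $\Pi_j(w_j\cdot\eta\circ\theta_j)=m_j+(\cK m)_j=e_j$.
Finally, replace $\eta(z)$ by $(\eta(z)+\overline{\eta(\bar{z})})/2$
 to make it real.
\end{proof}

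\subsection{Admissible configurations}
\label{subsec:configurations}
Let $n \geq 0$.
Consider a table $h$ with Lazutkin map $L$, a number $r_0>0$,
 and collars $\cC_1,\dots,\cC_n$.
We call $(h,r_0,\cC_1,\dots,\cC_n)$ an {\it admissible configuration}
 if the following conditions hold.
\begin{enumerate}
\item[(A1)] $h$ is non-degenerate,
 $L$ is holomorphic on $A(r_0)$ with $\Rea L'>0$,
 and $h$ is real holomorphic on $D_0 \cup D_1 \cup \dots \cup D_n$,
 where $D_0=L(A(r_0))$.
\item[(A2)] For $1 \leq j \leq n$,
 the map $U_j$ represents a $q_j$-caustic of $h$,
 and $\Rea a_j>0$ on $A(r_j)$.
\item[(A3)] The collars are separated and $1+\cK$ is invertible.
\item[(A4)] $D_0$ is disjoint from $\Gamma_1,\dots,\Gamma_n$,
 and $\del D_0$ contains a {\it free point},
 that is, a point outside $D_1 \cup \dots \cup D_n$.
\end{enumerate}
The annulus $D_0$ is the reserve from which the next collar is made.
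The next proposition is the inductive step.
\begin{prop}
\label{prop:step}
Let $(h,r_0,\cC_1,\dots,\cC_n)$ be an admissible configuration.
For every sufficiently large integer $q$,
 there exists an admissible configuration
 $(h^*,r_0^*,\cC_1^*,\dots,\cC_{n+1}^*)$
 whose collars have the periods $q_1,\dots,q_n,q$.
As $q \to \infty$,
\begin{enumerate}
\item every compact subset of $\Int D_0$ is eventually contained in $\Int D_0^*$,
 and $h^* \to h$ uniformly on it,
\item $r_j^* \leq r_j$, $r_j^* \to r_j$,
 and $\|U_j^*-U_j\|_{r_j^*} \to 0$ for $1 \leq j \leq n$,
\item the support function of the new caustic tends to $h$ in $C^2(\TT)$.
\end{enumerate}
\end{prop}
\begin{proof}[Proof of Theorem \ref{thm:main} from Proposition \ref{prop:step}]
Take $r_0>0$ so small that $L$ is holomorphic on $A(r_0)$ with $\Rea L'>0$
 and $h$ is holomorphic on $D_0$.
Take $\rho>0$ with $A(2\rho) \subset \Int D_0$.
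These properties persist when $h$ is replaced by $(1-t)h+th_\star$
 with small $t$.
By Lemma \ref{lemma:non-degenerate},
 we may therefore assume that $h$ is non-degenerate.
Then $(h,r_0)$ is an admissible configuration with $n=0$.

Apply Proposition \ref{prop:step} repeatedly,
 with periods $q_1<q_2<\cdots$ in $Q$.
Let $h_n$ and $U_{j,n}$ $(j \leq n)$
 be the table and the maps after the $n$-th step.
By taking each $q_n$ large enough, we can ensure the following.
The annulus $A(2\rho)$ stays in the interior of the current $D_0$.
The width of the $j$-th collar stays above half of its first value,
 which we call $2\rho_j$.
The numbers $\|h_n-h_{n-1}\|_{2\rho}$
 and $\|U_{j,n}-U_{j,n-1}\|_{\rho_j}$ $(j<n)$
 are smaller than a positive number $\epsilon_n$,
 which may be chosen after the $(n-1)$-st step.

By Cauchy's estimates, $R>0$ and (\ref{eqn:convex})
 are open conditions for these norms.
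Choose $\epsilon_1<\epsilon/2$ and $\epsilon_n \leq \epsilon_{n-1}/2$,
 so small that changes of size $2\epsilon_n$ preserve these conditions
 for $h_{n-1}$ and for $U_{j,n-1}$, $j<n$.
Then $h_n$ converges on $A(2\rho)$ to a table $h_\infty$
 with $\|h_\infty-h\|_\rho<\epsilon$.
For each $j$, the maps $U_{j,n}$ converge on $A(\rho_j)$
 to a map which satisfies $E_j=0$ and (\ref{eqn:convex}) for $h_\infty$.
It represents a $q_j$-caustic of $h_\infty$.
By the third item of the proposition,
 we can also arrange that these caustics converge to the boundary.
\end{proof}

\subsection{Persistence of rational caustics}
\label{subsec:Newton}
Fix an admissible configuration $(h,r_0,\cC_1,\dots,\cC_n)$.
Let $q$ be a large integer and put $\omega=2\pi/q$.
In the rest of this section, $C$, $c$, and the constants in $O(\cdot)$
 are positive and do not depend on $q$.

We first place the new collar.
The real-analytic function $x \mapsto \Img\alpha(x+ir_0)$ on $\TT$
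 is not constant.
Otherwise the harmonic function $\Img\alpha$, which vanishes on $\TT$,
 would be a multiple of $\Img x$,
 and the periodic function $\alpha$ would be constant.
The free points form a non-empty open subset of $\del D_0$,
 invariant under conjugation.
Hence we can fix real numbers $\xi,\xi',b,b'$ such that
 $L(\xi+ir_0)$ and $L(\xi'+ir_0)$ are free points and
\begin{equation}
\label{eqn:order}
 \Img\alpha(\xi'+ir_0)<b<b'<\Img\alpha(\xi+ir_0).
\end{equation}
With the notation of Lemma \ref{lemma:formal}, put
\begin{equation*}
 \cC_{n+1}=(q_{n+1},U_{n+1},r_{n+1},\xi_{n+1})=(q,U_{16,\omega},r_0,\xi),
 \qquad
 Y=L(\Int A(r_0+b'\omega^2)).
\end{equation*}
The annulus $D_{n+1}$ sticks out of $Y$ near $L(\xi+ir_0)$,
 and $Y$ sticks out of $D_{n+1}$ near $L(\xi'+ir_0)$.
The next reserve will be cut out of $Y$.
As $q \to \infty$,
\begin{equation}
\label{eqn:limits}
 U_{n+1} \to L,\quad \theta_{n+1} \to L,\quad
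 w_{n+1} \to L'/2,\quad a_{n+1}/\omega \to \ell/4
\end{equation}
 uniformly on a fixed neighborhood of $A(r_0)$.
For large $q$, Lemma \ref{lemma:formal} gives
\begin{equation}
\label{eqn:initial}
 \|E_{n+1}(h,U_{n+1})\|_{r_0} \leq q^{-36}.
\end{equation}

Consider data $\tilde{h}$ and $(\tilde{U}_j,\tilde{r}_j)$, $1 \leq j \leq n+1$.
We keep $q_j$ and $\xi_j$, and put a tilde on the associated objects.
We call the data {\it nearby} if
\begin{itemize}
\item $r_j-3q^{-3} \leq \tilde{r}_j \leq r_j$,
 and $\tilde{U}_j$ is a real holomorphic map of degree one on $A(\tilde{r}_j)$,
\item $\tilde{h}$ is real holomorphic on
 $\tilde{X}=Y \cup \tilde{D}_1 \cup \dots \cup \tilde{D}_{n+1}$,
\item the derivatives of orders $0,\dots,3$
 of $\tilde{U}_j-U_j$ on $A(\tilde{r}_j)$ and of $\tilde{h}-h$ on $\tilde{X}$
 are bounded by $q^{-11}$.
\end{itemize}
The last condition makes sense for large $q$,
 since $\tilde{X}$ then lies in an arbitrarily small neighborhood
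 of $D_0 \cup \dots \cup D_n$.
\begin{lemma}
\label{lemma:uniform}
For large $q$, all nearby data define separated collars,
 and the following hold for $1 \leq j,k \leq n+1$.
\begin{enumerate}
\item On $A(\tilde{r}_j)$, the functions $\Rea\tilde{U}_j'$, $|\tilde{w}_j|$,
 and $\Rea\tilde{a}_j/\omega_j$ are at least $c$,
 and $|\tilde{U}_j'|$, $|\tilde{w}_j|$, and $|\tilde{a}_j|/\omega_j$
 are at most $C$.
\item $\dist(\tilde{\Gamma}_j,\tilde{D}_k) \geq c$ for $j \neq k$,
 and $\dist(\tilde{\Gamma}_j,Y) \geq cq^{-2}$.
\item $1+\tilde{\cK}$ is invertible and $\|(1+\tilde{\cK})^{-1}\| \leq C$.
\end{enumerate}
\end{lemma}
\begin{proof}
The differences $\tilde{\theta}_j-\theta_j$ and $\tilde{w}_j-w_j$
 are $O(q^{-10})$ together with three derivatives,
 and $(\tilde{a}_j-a_j)/\omega_j=O(q^{-10})$.
So the first item follows from (A2) and (\ref{eqn:limits}).

As $q \to \infty$, the sets $\tilde{D}_j$ and $\tilde{\Gamma}_j$
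 tend to $D_j$ and $\Gamma_j$ for $j \leq n$.
The sets $\tilde{D}_{n+1}$ and $Y$ tend to $D_0$,
 and $\tilde{\Gamma}_{n+1}$ tends to the pair of free points $L(\xi\pm ir_0)$.
By (A3) and (A4), this proves the second item,
 except for the distance from $\tilde{\Gamma}_{n+1}$ to $Y$.
The map $L$ is biholomorphic on a fixed neighborhood of $A(r_0)$,
 and (\ref{eqn:alpha}) gives
\begin{equation}
\label{eqn:position}
 L^{-1}(\tilde{\theta}_{n+1}(t))=t+\omega^2\alpha(t)+O(\omega^4)
 \qquad (t \in A(\tilde{r}_{n+1})).
\end{equation}
On the upper segment of $\tilde{J}_{n+1}$,
 the imaginary part of the right-hand side is
 $r_0+\omega^2\Img\alpha(\xi+ir_0)+O(\omega^3)$.
By (\ref{eqn:order}), this exceeds $r_0+b'\omega^2$ by at least $c\omega^2$.
The lower segment is symmetric.
This completes the second item.

For $j \neq k$, the second item shows that
 $\tilde{K}_{jk}$ and $\del_x\tilde{K}_{jk}$ are bounded by $C$.
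The same is true for $j=k$ away from $x=t$, by (\ref{eqn:Lipschitz}).
Near $x=t$, write $\kappa(z)$ as $(2\pi iz)^{-1}$ plus a holomorphic function.
The singular parts contribute
\begin{equation*}
 \frac{H(t,x)-H(t,t)}{2\pi i(t-x)},\qquad
 H(t,x)=\frac{\tilde{w}_j(x)\,\tilde{\theta}_j'(t)}
 {\tilde{w}_j(t)\int_0^1\tilde{\theta}_j'(t+s(x-t))\,ds},
\end{equation*}
 to $\tilde{K}_{jj}$.
The function $H$ has two bounded derivatives in $x$.
So $\tilde{K}_{jj}$ and $\del_x\tilde{K}_{jj}$ are bounded by $C$ as well.
The same formulas show that $\tilde{K}_{jk}-K_{jk}$
 tends to zero uniformly for $j,k \leq n$.

Therefore the blocks $\tilde{\cK}_{jk}$ with $j,k \leq n$
 tend in norm to those of the operator $\cK$ of the given configuration.
By (\ref{eqn:blocks}), all blocks are bounded.
By (\ref{eqn:blocks}) and (\ref{eqn:Riemann}),
 $\|\tilde{\cK}_{n+1,k}\| \leq C\omega$ for every $k \leq n+1$.
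Thus
\begin{equation*}
 1+\tilde{\cK}=
\begin{pmatrix} 1+\cK & O(1) \\ 0 & 1 \end{pmatrix}+o(1)
\end{equation*}
 uniformly in the nearby data.
The third item follows from (A3).
\end{proof}

The next lemma is one step of the Newton method.
\begin{lemma}
\label{lemma:Newton}
The following holds for large $q$.
Let $0<\sigma \leq q^{-3}$, and suppose that nearby data satisfy
 $\|E_j(\tilde{h},\tilde{U}_j)\|_{\tilde{r}_j} \leq \sigma^{12}$ for all $j$.
Put $\hat{r}_j=\tilde{r}_j-\sigma$.
Then there exist real holomorphic maps $\hat{U}_j$ of degree one
 on $A(\hat{r}_j)$ with $\hat{D}_j \subset \tilde{D}_j$,
 and a real holomorphic function $\hat{h}$
 on $\hat{X}=Y \cup \bigcup_j\hat{D}_j$, such that
\begin{enumerate}
\item the derivatives of orders $0,\dots,3$
 of $\hat{U}_j-\tilde{U}_j$ on $A(\hat{r}_j)$
 and of $\hat{h}-\tilde{h}$ on $\hat{X}$ are bounded by $\sigma^4$,
\item $\|E_j(\hat{h},\hat{U}_j)\|_{\hat{r}_j} \leq (\sigma/2)^{12}$ for all $j$.
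\end{enumerate}
\end{lemma}
\begin{proof}
The constants below do not depend on $\sigma$.
We first correct the table.
Put $e_j=-\Pi_j(\tilde{w}_j\cdot\tilde{h}\circ\tilde{\theta}_j)$.
By (\ref{eqn:action}), $\|e_j'\|_{\tilde{r}_j} \leq Cq\sigma^{12}$.
Since $e_j$ has zero mean on each horizontal circle,
 $\|e_j\|_{\tilde{r}_j} \leq Cq\sigma^{12}$.
Let $\eta$ be the function given by Lemma \ref{lemma:linear}.
Put $s_j=\tilde{r}_j-\sigma/2$ and
\begin{equation*}
 Z=Y \cup \bigcup_j\tilde{\theta}_j(A(s_j)).
\end{equation*}
By (\ref{eqn:Lipschitz}) and Lemma \ref{lemma:uniform},
 the distance from $Z$ to $\bigcup_k\tilde{\Gamma}_k$ is at least $c\sigma$.
Hence
\begin{equation}
\label{eqn:eta bound}
 |\eta^{(l)}| \leq Cq\sigma^{11-l} \leq \sigma^4
 \quad\text{on } Z \qquad (0 \leq l \leq 3).
\end{equation}
Put $\hat{h}=\tilde{h}+\eta$ and $F_j=E_j(\hat{h},\tilde{U}_j)$.
Since $E_j$ is linear in the table and involves only one derivative of it,
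 $\|F_j\|_{s_j} \leq Cq\sigma^{10}$.
By the choice of $\eta$,
 we have $\Pi_j(\tilde{w}_j\cdot\hat{h}\circ\tilde{\theta}_j)=0$.
So (\ref{eqn:action}) gives $P_j(\tilde{U}_j'F_j)=0$.

Next we correct the circles.
Let $\bar{a}_j$ be the function $a$ of the pair $(\hat{h},\tilde{U}_j)$.
By (\ref{eqn:eta bound}) and Lemma \ref{lemma:uniform},
 $\Rea\bar{a}_j \geq c\omega_j$ and $|\bar{a}_j| \leq C\omega_j$ on $A(s_j)$.
Lemma \ref{lemma:difference} gives a real holomorphic function $u_j$ with
\begin{equation*}
 \nabla(\bar{a}_j\nabla u_j)=-\tilde{U}_j'F_j,\qquad
 \|u_j\|_{s_j} \leq Cq^4\sigma^{10} \leq \sigma^8,
\end{equation*}
 where $\nabla$ is taken with $\omega_j$.
Put $\hat{U}_j=\tilde{U}_j+\tilde{U}_j'u_j$.
By Cauchy's estimates, the derivatives of orders $0,\dots,3$
 of $\hat{U}_j-\tilde{U}_j$ are at most $C\sigma^5 \leq \sigma^4$
 on $A(\hat{r}_j)$.

Let $x \in A(\hat{r}_j)$.
By (\ref{eqn:Lipschitz}), the point $\tilde{\theta}_j(x)$ is
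 at distance at least $c\sigma$ from the boundary of $\tilde{\theta}_j(A(s_j))$,
 while $|\hat{\theta}_j(x)-\tilde{\theta}_j(x)| \leq C\sigma^8$.
So the segment from $\tilde{\theta}_j(x)$ to $\hat{\theta}_j(x)$
 lies in $\tilde{\theta}_j(A(s_j))$.
In particular, $\hat{D}_j \subset \tilde{D}_j$ and $\hat{X} \subset Z$,
 and the first item holds.

The function $\hat{h}$ has three bounded derivatives on these segments.
By Taylor's formula and (\ref{eqn:LM}),
\begin{equation*}
 E_j(\hat{h},\hat{U}_j)
 =F_j+D_UE_j(\hat{h},\tilde{U}_j)[\tilde{U}_j'u_j]+O(\sigma^{16})
 =F_j'u_j+O(\sigma^{16})
\end{equation*}
 on $A(\hat{r}_j)$.
Since $\|F_j'\|_{\hat{r}_j} \leq Cq\sigma^9$,
 the right-hand side is $O(\sigma^{16})$.
This is at most $(\sigma/2)^{12}$ for large $q$.
\end{proof}

\subsection{Proof for the general case}
\label{subsec:proof}
We can now prove Proposition \ref{prop:step}.
Put $\sigma_\nu=2^{-\nu}q^{-3}$ for $\nu \geq 0$.
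By (A2) and (\ref{eqn:initial}),
 the data $h$ and $(U_j,r_j)$, $1 \leq j \leq n+1$,
 satisfy the hypothesis of Lemma \ref{lemma:Newton} with $\sigma=\sigma_0$.
Since $\sum_\nu\sigma_\nu=2q^{-3}$ and $\sum_\nu\sigma_\nu^4<q^{-11}$,
 we can apply the lemma with $\sigma_0,\sigma_1,\dots$ in turn,
 and all the resulting data are nearby.

The maps converge uniformly on $A(r_j-2q^{-3})$ to maps $U_j^*$.
For each $j$, the annuli produced by the iteration are compact and decreasing,
 so all of them contain $\theta_j^*(A(r_j-2q^{-3}))$.
Hence the tables converge uniformly to a real holomorphic function $h^*$
 on the open set
\begin{equation*}
 Y \cup \bigcup_j\theta_j^*(\Int A(r_j-2q^{-3})).
\end{equation*}
Put $r_j^*=r_j-3q^{-3}$ and $\cC_j^*=(q_j,U_j^*,r_j^*,\xi_j)$
 for $1 \leq j \leq n+1$.
The data $h^*$ and $(U_j^*,r_j^*)$ are nearby,
 and $E_j(h^*,U_j^*)=0$ for all $j$.
By Lemma \ref{lemma:uniform}, (A3) holds and $\Rea a_j^*>0$ on $A(r_j^*)$.

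As $q \to \infty$, we have $h^* \to h$, $U_j^* \to U_j$ for $j \leq n$,
 and $U_{n+1}^* \to L$,
 all uniformly on a fixed complex neighborhood of $\TT$.
So, for large $q$, the function $h^*$ is a non-degenerate table,
 and (\ref{eqn:convex}) persists for $j \leq n$.
For $j=n+1$, the function $\delta$ tends to zero,
 and $g$ tends to $h$ on a fixed complex neighborhood of $\TT$.
Since $h+h''>0$, this gives (\ref{eqn:convex}) for $j=n+1$.
We have proved (A2) and the last two items of the proposition.

It remains to recover the reserve.
Let $R^*$ be the radius of curvature of $h^*$.
Since $R\circ L=\ell(L')^{-3}$, the function $R$ is bounded away from zero on $Y$,
 and $R^*/R=1+O(q^{-11})$ there.
On $\Int A(r_0+b'\omega^2)$, put
\begin{equation*}
 T(x)=\lambda\int_0^x\left(\frac{R^*}{R}\right)^{1/3}(L(y))\,dy,
\end{equation*}
 where $\lambda>0$ is chosen so that $T$ has degree one.
Then $T$ is $O(q^{-11})$-close to the identity in the $C^1$ sense,
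 and the Lazutkin map of $h^*$ is $L^*=L\circ T^{-1}$.
Put $r_0^*=r_0+b\omega^2$.
Since $b<b'$, the map $L^*$ is holomorphic on $A(r_0^*)$,
 it is $O(q^{-11})$-close to $L$ there in the $C^1$ sense,
 and $D_0^*=L^*(A(r_0^*))$ is contained in $Y$.
This proves (A1) and the first item of the proposition.
By Lemma \ref{lemma:uniform},
 $D_0^*$ is disjoint from $\Gamma_1^*,\dots,\Gamma_{n+1}^*$.

Finally, we show that $z=L^*(\xi'+ir_0^*)$ is a free point.
It tends to the free point $L(\xi'+ir_0)$ of the old configuration,
 so it lies outside $D_1^* \cup \dots \cup D_n^*$ for large $q$.
Suppose that $z=\theta_{n+1}^*(t)$ for some $t \in A(r_{n+1}^*)$.
By (\ref{eqn:position}), $t=\xi'+ir_0+O(\omega^2)$.
Taking imaginary parts in (\ref{eqn:position})
 and using $\Img t \leq r_0$, we get
\begin{equation*}
 r_0+b\omega^2 \leq r_0+\omega^2\Img\alpha(\xi'+ir_0)+O(\omega^4).
\end{equation*}
This contradicts (\ref{eqn:order}) for large $q$.
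Hence (A4) holds.
The proof of Proposition \ref{prop:step},
 and with it the proof of Theorem \ref{thm:main}, is complete.

\section{Constant width case}
\label{sec:width}
To prove Theorem \ref{thm:width}, we repeat the construction
 with corrections satisfying $\eta(z+\pi)=-\eta(z)$.
These do not change the width.
In (\ref{eqn:eta}) and in the first term of (\ref{eqn:kernel}),
 replace $\kappa(z)$ by
\begin{equation*}
 \kappa(z)-\kappa(z+\pi)=\frac{1}{2\pi i\sin z}.
\end{equation*}
Then $\eta$ has the required symmetry,
 and it has additional singularities on the arcs $\Gamma_k+\pi$.
Accordingly, we make two changes
 in the definition of an admissible configuration.
We require each $\Gamma_j+\pi$ to be disjoint from
 $D_0 \cup D_1 \cup \dots \cup D_n$.
We call a point $z \in \del D_0$ free only if, in addition,
 $z+\pi$ lies outside this union.
The free points still form an open subset of $\del D_0$,
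 invariant under conjugation.

With these changes, all nearby data satisfy
\begin{equation}
\label{eqn:antipodal}
 \dist(\tilde{\Gamma}_j+\pi,\tilde{X}) \geq c \qquad (1 \leq j \leq n+1)
\end{equation}
 for large $q$.
Indeed, $\tilde{X}$ tends to $D_0 \cup \dots \cup D_n$,
 and $\tilde{\Gamma}_{n+1}$ tends to a pair of free points.
By (\ref{eqn:antipodal}), the new term in each kernel $K_{jk}$ has no pole,
 and it satisfies the same bounds and continuity properties
 as the kernels with $j \neq k$.
The new term in $\eta$ and its derivatives of order at most three
 are bounded on $\tilde{X}$ by $C\max_j\|e_j\|_{\tilde{r}_j}$.
So the proofs of Lemmas \ref{lemma:linear}, \ref{lemma:uniform},
 and \ref{lemma:Newton} remain valid.
In Section \ref{subsec:proof},
 the first new requirement follows from (\ref{eqn:antipodal}),
 since $D_0^* \subset Y$.
The second holds for $z=L^*(\xi'+ir_0^*)$,
 since $z+\pi$ tends to a point outside $D_0 \cup \dots \cup D_n$.
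Thus Proposition \ref{prop:step} holds in the modified setting,
 with $h^*$ of the same width as $h$.

It remains to start the induction.
The table $h_\star$ in Lemma \ref{lemma:non-degenerate} has constant width,
 and hence so does $(1-t)h+th_\star$.
So we may assume that $h$ is non-degenerate.
We have to find $z \in \del D_0$ with $z+\pi \notin D_0$.
Suppose that there is none.
Each of the two components of the complement of $D_0$
 is then disjoint from the boundary of the compact set $D_0+\pi$.
Being connected and unbounded, it is disjoint from $D_0+\pi$.
Hence $D_0+\pi \subset D_0$, and so $D_0+\pi=D_0$.
The map $x \mapsto L^{-1}(L(x)+\pi)$ is then a conformal automorphism
 of $\Int A(r_0)$ of order two, which preserves $\TT$ and its orientation.
It must be $x \mapsto x+\pi$.
It follows that $L'$ and $R$ are $\pi$-periodic.
But $R(\theta)+R(\theta+\pi)$ is constant for a table of constant width.
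So $R$ is constant and the table is a disk,
 which contradicts non-degeneracy.

Therefore $(h,r_0)$ is admissible in the modified sense.
The induction in Section \ref{subsec:configurations}
 gives a table $h_\infty$ of constant width,
 and Theorem \ref{thm:width} is proved.

\end{document}
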